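\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}

\title[Global Existence for gKPZ under Optimal Growth]{Global-in-Time Existence for the
generalised KPZ Equation in any Dimension, without Symmetry and under Optimal Growth}
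\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60H17, 60L30, 35B44, 35B51}

\begin{document}

\begin{abstract}
We prove that the scalar generalised KPZ equation is pathwise globally well-posed on the
torus of any dimension, throughout the subcritical regime, for every limit of smooth
admissible models and for unbounded coefficients satisfying a condition of Osgood type.
This removes three hypotheses from a recent theorem of Sauer and Steele: dimension one,
reflection symmetry of the model, and boundedness of the coefficients. The main step is to
show that a solution can only explode in the supremum norm. To do so we follow it over many
short time steps, on each of which it is close to a deterministic flow that improves its
modulus of continuity. Two counterexamples show that the Osgood condition is optimal and
that the theorem fails for systems, even with trigonometric coefficients and no gradient terms.
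\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the scalar generalised KPZ equation
\begin{equation}\label{eq:gKPZ}
(\partial_t-\Delta)u=\Gamma(u)(\nabla u,\nabla u)+g(u)\cdot\nabla u+h(u)+\sigma(u)\cdot\xi,
\qquad u(0)=\psi,
\end{equation}
on $\R_+\times\T^d$, where $\T=\R/2\pi\mathbb Z$. The coefficients $\Gamma,g,h,\sigma$ are
smooth functions on $\R$ with values in the bilinear forms on $\R^d$, in $\R^d$, in $\R$ and
in $\R^m$ respectively. The noise $\xi$ has parabolic H\"older regularity $\kappa-2$ with
$\kappa\in(0,1)$, so that the equation is singular and subcritical. We make the customary
assumption $2/\kappa\notin\mathbb N$, which rules out noise symbols of integer degree, and we fix
$\theta\in(0,\kappa)$ and $N=\lceil2/\kappa\rceil+2$. Given an admissible model $Z$ and
$\psi\in C^\theta(\T^d)$, the theory of regularity structures \cite{H0,BHZ,BCCH} provides a
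solution up to the time $T_*\in(0,\infty]$ at which its $C^\theta$ norm explodes.

Sauer and Steele \cite{SS26} recently proved that $T_*=\infty$ if $d=m=1$, the coefficients
are bounded together with sufficiently many derivatives, and $Z$ is a limit of renormalised
smooth models whose counterterms respect the reflection $x\mapsto-x$. They follow the strategy
that Esquivel and Schwarzfischer \cite{ES26} introduced for the case $\Gamma=g=h=0$. It has two
steps.
\begin{enumerate}
\item Bound the supremum norm by comparing $u$ with solutions started from constants.
\item Show that a solution can be continued for as long as it stays bounded.
\end{enumerate}
The second step is the delicate one, because the quadratic term is critical for bounded data.
In \cite{SS26} it is carried out with an integrating factor built from the change of variables
that linearises the deterministic equation. No such change of variables exists for a general
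form $\Gamma$ when $d\ge2$. Symmetry is then used to check that the transformed equation has the
correct counterterms.

Our argument for the second step does not transform the equation and never solves it from
merely bounded data. We work at the length scale on which $u$ currently oscillates by a small
fixed amount. For one time step at this scale, $u$ is close to a solution of the deterministic
equation. A large but fixed number of such steps reduces the oscillation, by a two-point maximum
principle. Counterterms play no role, so the argument applies to every admissible model.

For the first step we keep the barriers of \cite{ES26}, but adapt their height and lifetime to
the size of the coefficients. This leads to the following notion.

\begin{definition}\label{def:gauge}
A \emph{gauge} is a pair of continuous functions $\rho\colon\R\to(0,\infty)$ and
$\omega\colon\R\to[1,\infty)$ such that $\rho(r)\asymp\rho(a)$ and $\omega(r)\asymp\omega(a)$
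uniformly over $|r-a|\le\rho(a)$. It \emph{controls} the coefficients if, uniformly on $\R$ and
for $0\le k\le N$,
\[
|\Gamma^{(k)}|\lesssim\rho^{-1-k},\qquad
|g^{(k)}|\lesssim\omega^{1/2}\rho^{-k},\qquad
|\sigma^{(k)}|\lesssim\omega^{\kappa/2}\rho^{1-k},\qquad
\operatorname{sgn}(r)\,h(r)\lesssim\rho(r)\omega(r).
\]
We set $\Theta(a)=\int_0^a\frac{dr}{\rho(r)\omega(r)}$.
\end{definition}

Thus $\rho(a)$ is the distance over which the coefficients vary near the level $a$, and
$1/\omega(a)$ is the time the equation needs to move the solution by that distance. We write
$\cM$ for the closure of the set of all smooth admissible models, and $\|Z\|_T\ge1$ for the norm
of $Z$ on $[-2,T+3]\times\T^d$.

\begin{theorem}\label{thm:main}
Let $d,m\ge1$. Suppose that the coefficients are controlled by a gauge with
\begin{equation}\label{eq:osgood}
\int_0^\infty\frac{dr}{\rho(r)\omega(r)}=\int_{-\infty}^0\frac{dr}{\rho(r)\omega(r)}=\infty.
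\end{equation}
Then $T_*=\infty$ for every $Z\in\cM$ and $\psi\in C^\theta(\T^d)$. There is a constant $C$,
independent of $Z$, $\psi$ and $T$, such that
\begin{equation}\label{eq:apriori}
\sup_{t\le T}\|\Theta(u(t))\|_\infty\le\|\Theta(\psi)\|_\infty+C\bigl(1+T\|Z\|_T^{2/\kappa}\bigr).
\end{equation}
For every $T$, the map $(\psi,Z)\mapsto u\in L^\infty([0,T];C^\theta)$ is locally Lipschitz.
\end{theorem}

\begin{remark}
The class $\cM$ contains every limit of renormalised smooth models. In particular it contains
the BPHZ lift of any noise covered by \cite{CH,HS}, with no assumption of symmetry. With
$\ang r=1+|r|$ and $L(r)=\log(e+|r|)$, the following growth rates satisfy the hypothesis.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}cc|cccc@{}}
\toprule
$\rho$&$\omega$&$\Gamma^{(k)}$&$g^{(k)}$&$\sigma^{(k)}$&$\operatorname{sgn}(r)h$\\
\midrule
$1$&$1$&$1$&$1$&$1$&$1$\\
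$1$&$\ang r$&$1$&$\ang r^{1/2}$&$\ang r^{\kappa/2}$&$\ang r$\\
$\ang r/2$&$L$&$\ang r^{-1-k}$&$\ang r^{-k}L^{1/2}$&$\ang r^{1-k}L^{\kappa/2}$&$\ang rL$\\
\bottomrule
\end{tabular}
\end{center}
The first row contains the theorem of \cite{SS26}. In that row $\Theta(r)=r$, so
\eqref{eq:apriori} gives moments of all orders for $\sup_{t\le T}\|u(t)\|_\infty$ whenever the
model has them. The condition on $h$ is one-sided and involves no derivatives, so a damping
such as $h(u)=-u^3$ is always allowed.
\end{remark}

It is natural to ask whether \eqref{eq:osgood} can be weakened, and whether $u$ may be
vector-valued. The answer to both questions is negative.

\begin{theorem}\label{thm:sharp}
Let $d,m\ge1$ and let $(\rho,\omega)$ be any gauge for which \eqref{eq:osgood} fails. There
are coefficients controlled by it, with $g=h=0$, and a model $Z\in\cM$ such that the solution
with $\psi=0$ explodes in finite time.
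\end{theorem}

In particular, the exponent $\kappa/2$ cannot be increased in the second or third row of the
table.

\begin{theorem}\label{thm:system}
Let $\kappa\in(2/3,1)$. There is a system $(\partial_t-\partial_x^2)u=\sigma(u)\xi$ for
$u\colon\R_+\times\T\to\R^4$, with $\sigma$ a trigonometric polynomial, that has the following
property. For a suitable sequence of smooth noises, the canonical lifts converge to a model for
which the solution from a smooth initial condition explodes in finite time.
\end{theorem}

This system describes a loop in a flat torus and is of the type studied in \cite{BGHZ}. Both
counterexamples are pathwise statements and say nothing about the almost sure behaviour of BPHZ
solutions. We also do not treat infinite volume.

Before \cite{ES26}, a priori bounds for the generalised parabolic Anderson model were known in
part of the subcritical regime; see \cite{CFW}, and \cite{SZZ} for the plane. Comparison arguments
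for that equation appear already in \cite{CFG}. For space-time white noise in one dimension,
global solutions have been obtained by It\^o calculus: in \cite{BGN} for a quasilinear version of
\eqref{eq:gKPZ}, and in \cite{DKZ} for reaction-diffusion equations with
$\sigma(u)=o(|u|(\log|u|)^{1/4})$. The latter exponent matches the third row of the table as
$\kappa\uparrow1/2$. For rough differential equations, an optimal integral test for explosion is
due to Davie \cite{Dav}, and Ying \cite{Yin} treats branched rough paths and suggests an extension
to singular SPDEs. Like the examples in \cite{Yin}, our proof of Theorem~\ref{thm:sharp} uses a
non-trivial lift of the zero noise. A model of this kind also appears in \cite{GH}. The comparison
with a deterministic profile is taken from \cite{SS26}, and passing to a scale at which the noise
is negligible is a familiar device for coercive equations, see \cite{CG}. The two-point maximum
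principle is classical \cite{IL,AC}.

Section~\ref{sec:cont} carries out the second step and Section~\ref{sec:global} the first. One
algebraic lemma is postponed to Section~\ref{sec:local}. The counterexamples are in
Section~\ref{sec:explosion}.

\section{Continuation of Bounded Solutions}\label{sec:cont}

In this section the coefficients are arbitrary smooth functions and $Z$ is any admissible model.
We begin by fixing the setting.

Let $\cF$ be the smallest set of symbols containing every product
\[
X^k\,\cI\tau_1\cdots\cI\tau_j\,\pi,\qquad j\ge0,\quad
\pi\in\{\one,\ \Xi_l,\ \cI_i\tau',\ \cI_i\tau'\,\cI_{i'}\tau''\},
\]
whose arguments $\tau_1,\dots,\tau_j,\tau',\tau''$ are non-polynomial elements of $\cF$. Here
$\cI_i=D_i\cI$ is a spatial derivative, and $\cI$ annihilates polynomials. Degrees are parabolic,
with $|\Xi_l|=\kappa-2$, $|\cI\tau|=|\tau|+2$ and $|\cI_i\tau|=|\tau|+1$. Let $n(\tau)$ be the number
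of noises in $\tau$. By induction, a non-polynomial $\tau\in\cF$ satisfies
\begin{equation}\label{eq:degree}
|\tau|-n(\tau)\kappa+2\in\{0,1,2,\dots\},
\end{equation}
and this number is positive if $X$ occurs in $\tau$. Let $\cF_-$ be the finite set of symbols of
negative degree. Fix $\bar\gamma>0$ smaller than all positive degrees in $\cF$, and put
$\gamma=2-\kappa+\bar\gamma\in(1,2)$.

We use the regularity structure of \cite[Section~8]{H0}, restricted to the symbols that enter the
equation. These are the polynomials, the symbols $\tau,\cI\tau,\cI_i\tau$ with $\tau\in\cF_-$, and the
products $X^k\cI\tau_1\cdots\cI\tau_j$ of degree less than $\gamma$. A model on a larger truncation
restricts to this one and gives the same solution. Models are written $Z=(\Pi,G)$, with
re-expansion maps $G_{zz'}$. They are periodic in space and admissible for a truncated heat kernel
$K$. A model is \emph{smooth} if all the functions $(z,z')\mapsto(\Pi_z\tau)(z')$ are smooth.

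The solution of \eqref{eq:gKPZ} is $u=\cR U$, where $\cR$ is the reconstruction operator and
$U\in\mathcal D^{\gamma,\theta}$ solves
\begin{equation}\label{eq:fixed}
U=\cP\one_+F(U)+\cH\psi,\qquad F(U)=\Gamma(U)(DU,DU)+g(U)\cdot DU+h(U)+\sigma(U)\cdot\Xi.
\end{equation}
Here $\cP$ lifts convolution with the heat kernel, $\cH\psi$ is the Taylor lift of
$e^{t\Delta}\psi$, and $F(U)$ is truncated at degree $\bar\gamma$. We use the following facts from
\cite[Theorem~7.8, Proposition~7.11, Corollary~7.12]{H0}; see also \cite{BCCH}.
\begin{itemize}
\item[(L1)] There is a unique maximal solution. The function $u$ is continuous on
$[0,T_*)\times\T^d$, and $\|u(t)\|_{C^\theta}$ is locally bounded on $[0,T_*)$. This norm is unbounded
if $T_*<\infty$.
\item[(L2)] For $s<T_*$, the function $u(s+\cdot)$ is the solution started from $u(s)$ for the
time-shifted model.
\item[(L3)] If $T<T_*$, then the solutions for all nearby $(\psi,Z)$ exist up to time $T$ and depend
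on $(\psi,Z)$ in a Lipschitz way in $L^\infty([0,T];C^\theta)$.
\end{itemize}
We write $[\,\cdot\,]_\theta$ for the spatial H\"older seminorm.

A formal calculation explains the argument. The function $u(\lambda^2t,\lambda x)$ solves
\eqref{eq:gKPZ} with coefficients $(\Gamma,\lambda g,\lambda^2h,\lambda^\kappa\sigma)$ and a noise no larger
than $\xi$. A bounded solution with a very large H\"older norm oscillates at a very small scale
$\lambda$. At that scale it should behave like a solution of
\begin{equation}\label{eq:det}
(\partial_t-\Delta)v=\Gamma(v)(\nabla v,\nabla v).
\end{equation}
Bounded solutions of \eqref{eq:det} become flat at scale $\lambda$ after a large multiple of the
time $\lambda^2$, so the large H\"older norm cannot persist. To make this rigorous we need a version
of the local theory that respects scaling.

\begin{lemma}\label{lem:step}
For every $M\ge1$ there are $\eps_0\in(0,1)$ and $C_0\ge1$ with the following property. Suppose that
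$\|Z\|_0$, $\|\Gamma\|_{C^N}$ and $\|\psi\|_\infty$ are at most $M$, that $T\in(0,1]$, and that
\[
A=T^{\theta/2}[\psi]_\theta,\qquad
\delta=T^{\kappa/2}\|\sigma\|_{C^N}+T^{1/2}\|g\|_{C^N}+T\|h\|_{C^N}
\]
are at most $\eps_0$. Then $T_*>T$, and \eqref{eq:det} has a continuous solution $v$ on
$[0,T]\times\T^d$ with $v(0)=\psi$ that is classical for $t>0$. For $t\le T$,
\begin{align}
\|u(t)-v(t)\|_\infty&\le C_0\delta,\label{eq:step1}\\
\|u(t)-e^{t\Delta}\psi\|_\infty+T^{\theta/2}[u(t)-e^{t\Delta}\psi]_\theta&\le C_0(A^2+\delta).\label{eq:step2}
\end{align}
\end{lemma}

\begin{proof}
For $z=(t,x)$ let $|z|=|t|^{1/2}+|x|$. For a modelled distribution $f$ of order $\beta$ on
$(0,T]\times\T^d$, with components $|f|_\ell$ in degree $\ell<\beta$, put
\[
\|f\|_{\beta,\nu}=\sup_{z,\ell}\,t^{\frac{\ell-\nu}2}|f(z)|_\ell
+\sup_{z,z',\ell}\,(t\wedge t')^{\frac{\beta-\nu}2}\frac{|f(z)-G_{zz'}f(z')|_\ell}{|z-z'|^{\beta-\ell}},
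\]
where $0<|z-z'|\le(t\wedge t')^{1/2}$ in the second supremum. If $\nu$ is at most the lowest degree of
the sector containing $f$, this is the norm of $\mathcal D^{\beta,\nu}$ in \cite[Definition~6.2]{H0}.
For $W$ with values in the sector of $U$ and with $\cR W$ vanishing at $t=0$, the norm
$\|W\|_{\gamma,\theta}$ is equivalent to that of $\mathcal D^{\gamma,\theta}$ by \cite[Lemma~6.5]{H0}.
We set $\ang W=T^{\theta/2}\|W\|_{\gamma,\theta}$. The following estimates hold with constants that
depend on $M$ but not on $T$.
\begin{enumerate}
\item[(a)] If $f_i$ takes values in a sector of lowest degree $\alpha_i\ge\nu_i$, then
$\|f_1f_2\|_{\beta,\nu_1+\nu_2}\lesssim\|f_1\|_{\beta_1,\nu_1}\|f_2\|_{\beta_2,\nu_2}$ for
$\beta\le(\beta_1+\alpha_2)\wedge(\beta_2+\alpha_1)$ \cite[Proposition~6.12]{H0}.
\item[(b)] On bounded sets for $\|\cdot\|_{\gamma,0}$, composition with a function $f$ is bounded and
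Lipschitz in this norm, with constants $\lesssim\|f\|_{C^N}$ \cite[Proposition~6.13]{H0}.
\item[(c)] Let $\nu\ge\nu_0=2\theta\wedge\kappa$. Since $\theta<\nu_0\le\kappa$,
\cite[Theorem~7.1, Lemma~7.3]{H0} give
\[
\ang{\cP\one_+f}\lesssim T^{\nu_0/2}\|f\|_{\bar\gamma,\nu_0-2}\le T^{\nu/2}\|f\|_{\bar\gamma,\nu-2}.
\]
\item[(d)] By the usual heat kernel bounds, $\|\cH\psi\|_{\gamma,0}\lesssim\|\psi\|_\infty$ and
$\|D\cH\psi\|_{\gamma-1,\theta-1}\lesssim[\psi]_\theta$.
\item[(e)] $\|\cR W(t)\|_\infty+T^{\theta/2}[\cR W(t)]_\theta\lesssim\ang W$. For $|x-y|\ge\sqrt t$ this follows
from $|\cR W|\le t^{\theta/2}\|W\|_{\gamma,\theta}$. For $|x-y|\le\sqrt t$ it follows from the increment
bound, as all positive degrees in $W$ exceed $\theta$.
\end{enumerate}

Write $U=\cH\psi+W$. Then \eqref{eq:fixed} reads $W=\Phi_0(W)+\Phi_1(W)$, where $\Phi_0$ is the
contribution of the quadratic term and $\Phi_1$ that of the other three. If $\ang W,A\le1$, then (d)
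gives
\[
\|U\|_{\gamma,0}\lesssim1,\qquad\|DU\|_{\gamma-1,\theta-1}\lesssim T^{-\theta/2}(A+\ang W).
\]
The sector of $DU$ has lowest degree $\kappa-1>\theta-1$, and $(\gamma-1)+(\kappa-1)=\bar\gamma$.
Hence (a) and (b) yield the following bounds.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lcc@{}}
\toprule
Term $f$&$\nu$&Bound on $T^{\nu/2}\|f\|_{\bar\gamma,\nu-2}$\\
\midrule
$\Gamma(U)(DU,DU)$&$2\theta$&$(A+\ang W)^2$\\
$g(U)\cdot DU$&$1+\theta$&$T^{1/2}\|g\|_{C^N}$\\
$h(U)$&$2$&$T\|h\|_{C^N}$\\
$\sigma(U)\cdot\Xi$&$\kappa$&$T^{\kappa/2}\|\sigma\|_{C^N}$\\
\bottomrule
\end{tabular}
\end{center}
Differences are estimated in the same way, one factor at a time. By (c), there is $C\ge1$ such that
on the unit ball
\begin{align*}
\ang{\Phi_0(W)}&\le C(A+\ang W)^2,&
\ang{\Phi_0(W)-\Phi_0(\bar W)}&\le C(A+\ang W+\ang{\bar W})\ang{W-\bar W},\\
\ang{\Phi_1(W)}&\le C\delta,&
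\ang{\Phi_1(W)-\Phi_1(\bar W)}&\le C\delta\ang{W-\bar W}.
\end{align*}
Let $r_0=1/(16C)$ and $\eps_0=r_0/(2C)$. Then $\Phi=\Phi_0+\Phi_1$ and $\Phi_0$ both map the ball
$\ang W\le r_0$ into itself with Lipschitz constant at most $1/2$. Their fixed points $W$ and $W_0$
satisfy
\[
\ang W\le2\ang{\Phi(0)}\le2C(A^2+\delta),\qquad
\ang{W-W_0}\le2\ang{\Phi_1(W_0)}\le2C\delta.
\]
By (L1), $\cH\psi+W$ is the solution of \eqref{eq:fixed} and $T_*>T$.

The map $\Phi_0$ preserves the polynomial sector, so $W_0$ takes values in it. On this sector all
operations are the classical ones. Therefore $v=e^{t\Delta}\psi+\cR W_0$ is a mild solution of
\eqref{eq:det}. Since $\gamma>1$, its gradient is locally H\"older continuous for $t>0$, so it is a
classical solution there. The two estimates now follow from (e).
\end{proof}

We next show that \eqref{eq:det} improves a modulus of continuity. It is important that an additive
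error in the modulus is not amplified. Let $R,L>0$ be given, with $|\Gamma(r)(p,p)|\le L|p|^2$ for all
$r$ and $p$. For $r\ge0$ define
\[
\phi(t,r)=\frac2L\log\Bigl(1+(e^{LR}-1)\operatorname{erf}\frac r{4\sqrt t}\Bigr)\quad(t>0),
\qquad\phi(0,r)=2R\,\one_{r>0}.
\]
This function is lower semicontinuous, non-negative, and non-decreasing in $r$. Since $e^{L\phi/2}$
solves $\partial_t=4\partial_r^2$, we have for $t>0$
\begin{equation}\label{eq:phi}
\partial_t\phi=4\partial_r^2\phi+2L(\partial_r\phi)^2,\qquad
\phi(t,r)\le C_1\bigl(r/\sqrt t\,\bigr)^\theta,
\end{equation}
where $C_1=C_1(R,L)$. The bound holds because $\phi\le2R$ and $\phi\lesssim r/\sqrt t$.

\begin{lemma}\label{lem:twopoint}
Let $0\le s<s'$ and $c\ge0$. Let $v$ be continuous on $[s,s']\times\T^d$ and a classical solution of
\eqref{eq:det} for $t>s$. If
\[
v(t,x)-v(t,y)\le\phi(t,|x-y|)+c\qquad\text{for all }x,y\in\R^d
\]
holds at $t=s$, then it holds for all $t\in[s,s']$.
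\end{lemma}

\begin{proof}
For $\eps>0$ consider $v(t,x)-v(t,y)-\phi(t,|x-y|)-c-\eps(t-s)$. This function attains its supremum,
because it is upper semicontinuous, $v$ is periodic and $\phi$ is monotone in $r$. Suppose that the
maximum is positive. Then it is attained at a point with $t>s$ and $x\ne y$. With $e=(x-y)/|x-y|$ we
have $\nabla v(t,x)=\nabla v(t,y)=e\,\partial_r\phi$ there. The second variations in the directions $(e,-e)$
and $(e',e')$ with $e'\perp e$ give $\Delta v(t,x)-\Delta v(t,y)\le4\partial_r^2\phi$. Hence
\[
\partial_t\phi+\eps\le\partial_tv(t,x)-\partial_tv(t,y)\le4\partial_r^2\phi+2L(\partial_r\phi)^2,
\]
contradicting \eqref{eq:phi}. Now let $\eps\to0$.
\end{proof}

\begin{prop}\label{prop:smoothing}
Let $T<T_*$, $\|Z\|_T\le M$, and $|u|\le R$ on $[0,T]\times\T^d$. Then
\[
[u(t)]_\theta\le C(1\wedge t)^{-\theta/2}\qquad(0<t\le T),
\]
where $C$ depends only on $M$, $R$ and the $C^N$ norms of the coefficients on $[-R-1,R+1]$. In
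particular, if $T_*<\infty$, then $u$ is unbounded on $[0,T_*)\times\T^d$.
\end{prop}

\begin{proof}
By (L2) we may assume $T\le1$. Cutting off the coefficients outside a neighbourhood of $[-R,R]$ does
not affect $u$. After enlarging $M$, we may therefore assume that $R$ and all $C^N$ norms are at most
$M$. Take $\eps_0,C_0$ from Lemma~\ref{lem:step} and $C_1$ from \eqref{eq:phi}. Set
$\eps=\eps_0\wedge(16C_0)^{-1}$, and fix an integer $J$ with $C_1J^{-\theta/2}\le\eps/16$.

We must bound $S=\sup_{0<t\le T}t^{\theta/2}[u(t)]_\theta$, which is finite by (L1). We may assume that
\[
(J+1)(\eps/2S)^{2/\theta}\le\tfrac12\qquad\text{and}\qquad3MS^{-\kappa/\theta}\le\eps_0,
\]
since otherwise $S$ is already bounded. Choose $t$ with $t^{\theta/2}[u(t)]_\theta\ge S/2$, and put
\[
\lambda=\sqrt t\,(\eps/2S)^{1/\theta},\qquad s_j=t-(J+1-j)\lambda^2\quad(0\le j\le J+1).
\]
All the $s_j$ lie in $[t/2,t]$. By the definition of $S$,
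\begin{equation}\label{eq:scale}
\lambda^\theta[u(s_j)]_\theta\le\eps,\qquad\lambda^\theta[u(t)]_\theta\ge\eps/4.
\end{equation}
Thus Lemma~\ref{lem:step} applies on each interval $[s_j,s_{j+1}]$, with $A\le\eps$ and
$\delta\le3M\lambda^\kappa\le3MS^{-\kappa/\theta}$.

We claim that
\[
u(s_j,x)-u(s_j,y)\le\phi(j\lambda^2,|x-y|)+2jC_0\delta.
\]
For $j=0$ this holds because $|u|\le R$. To pass from $j$ to $j+1$, apply Lemma~\ref{lem:twopoint} on
$[j\lambda^2,(j+1)\lambda^2]$ to the solution of \eqref{eq:det} started from $u(s_j)$, and then use
\eqref{eq:step1}.

Put $B=C_1(J\lambda^2)^{-\theta/2}$ and $f(x)=\inf_y\{u(s_J,y)+B|x-y|^\theta\}$. Then $[f]_\theta\le B$. The
claim for $j=J$ and \eqref{eq:phi} give $0\le u(s_J)-f\le2JC_0\delta$. Consequently
\[
\lambda^\theta[e^{\lambda^2\Delta}u(s_J)]_\theta\le C_1J^{-\theta/2}+C_2J\delta
\]
with $C_2=C_2(M)$. Combining this with \eqref{eq:scale}, and with \eqref{eq:step2} on the last interval,
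we obtain
\[
\frac\eps4\le C_1J^{-\theta/2}+C_2J\delta+C_0(\eps^2+\delta)
\le\frac\eps8+3M(C_2J+C_0)S^{-\kappa/\theta}.
\]
This bounds $S$. The last assertion follows from (L1).
\end{proof}

\section{Global-in-Time Existence for gKPZ}\label{sec:global}

It remains to bound the supremum norm. The comparison principle rests on the fact that a smooth model
gives rise to a local equation. For renormalised models this is contained in \cite{BCCH,BB}. We need
it for all smooth admissible models, and give the short proof in Section~\ref{sec:local}.

\begin{lemma}\label{lem:local}
Let $Z$ be smooth and admissible. There is a smooth function $F_Z(z,r,p)$, polynomial of degree at most
two in $p$ and independent of $h$ and $\psi$, such that $u$ is a classical solution of
\[
(\partial_t-\Delta)u=F_Z(z,u,\nabla u)+h(u)\qquad(0<t<T_*).
\]
Moreover, $t^{(1-\theta)/2}\nabla u$ is bounded on $(0,T]\times\T^d$ for every $T<T_*$.
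\end{lemma}

\begin{prop}\label{prop:comparison}
Let $Z\in\cM$. Let $u^1,u^2$ be solutions with the same $\Gamma,g,\sigma$, and with $h^1\le h^2$ and
$\psi^1\le\psi^2$. Then $u^1\le u^2$ as long as both exist.
\end{prop}

\begin{proof}
By (L3) we may assume that $Z$ is smooth. Fix $T$ below both explosion times and let $w=u^1-u^2$. At a
positive spatial maximum of $w(t)$, with $0<t\le T$, we have $\nabla u^1=\nabla u^2=p$ and $\Delta w\le0$.
Lemma~\ref{lem:local} then gives
\[
\partial_tw\le F_Z(z,u^1,p)-F_Z(z,u^2,p)+h^2(u^1)-h^2(u^2)\le Ct^{\theta-1}w.
\]
Hence $w\exp(-2Ct^\theta/\theta)$ cannot attain a positive maximum over $[0,T]\times\T^d$ at a time $t>0$.
Since $w(0)\le0$, it follows that $w\le0$.
\end{proof}

The next lemma is the barrier argument of \cite{ES26}, rescaled according to the gauge.

\begin{lemma}\label{lem:barrier}
Suppose that $(\rho,\omega)$ controls the coefficients. There is $c\in(0,1]$ with the following property.
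Let $Z\in\cM$, $s\le T$, $s<T_*$ and $a\ge0$. If $u(s)\le a$, then
\[
u(t)\le a+\rho(a)\qquad\text{for }s\le t\le s+\frac c{\|Z\|_T^{2/\kappa}\,\omega(a)},\quad t<T_*.
\]
\end{lemma}

\begin{proof}
By (L2) we may take $s=0$. Write $\rho=\rho(a)$, $\omega=\omega(a)$ and $\Lambda=\|Z\|_T$. Since
$h\lesssim\rho\omega$ on $[a,a+\rho]$, there is a smooth $\bar h\ge h$ that equals a constant $C\rho\omega$ on this
interval, with $C$ independent of $a$. Let $b$ solve \eqref{eq:gKPZ} with $\bar h$ in place of $h$, started
from the constant $a+\rho/2$. By Proposition~\ref{prop:comparison}, it suffices to show that $b$ exists
and is at most $a+\rho$ on the stated time interval.

Write $b=a+\rho/2+\rho\tilde b$. Then $\tilde b$ solves \eqref{eq:gKPZ} with zero initial condition and with
coefficients
\[
(\tilde\Gamma,\tilde g,\tilde h,\tilde\sigma)(r)=(\rho\Gamma,\ g,\ \bar h/\rho,\ \sigma/\rho)(a+\rho/2+\rho r).
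\]
Multiply these by a fixed cut-off that is supported in $(-\frac12,\frac12)$ and equals $1$ on
$[-\frac13,\frac13]$. By Definition~\ref{def:gauge}, their $C^N$ norms are then bounded by constant multiples
of $1$, $\omega^{1/2}$, $\omega$ and $\omega^{\kappa/2}$ respectively.

To remove the dependence on the size of the model, let $E\tau=\Lambda^{-n(\tau)}\tau$ and
$Z'=(\Pi E,E^{-1}GE)$. This is an admissible model. The maps $G_{zz'}$ never increase the number of noises,
and the entries that preserve it come from translating $X$. Hence $\|Z'\|_0\lesssim1$. The map
$U\mapsto E^{-1}U$ turns a solution for $Z$ and $\tilde\sigma$ into a solution for $Z'$ and
$\Lambda\tilde\sigma$, with the same reconstruction.

Apply Lemma~\ref{lem:step} to the latter problem on an interval of length $c\Lambda^{-2/\kappa}/\omega$. We
have $A=0$ and $\delta\lesssim c^{\kappa/2}$. For small $c$, the solution exists and is bounded by $1/4$ in
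absolute value, by \eqref{eq:step2}. The cut-off therefore has no effect, and $b\le a+\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $T$ and let $\Lambda=\|Z\|_T$. Put $a_0=0\vee\max\psi$, $t_0=0$ and
\[
a_{j+1}=a_j+\rho(a_j),\qquad t_{j+1}=t_j+c\Lambda^{-2/\kappa}/\omega(a_j).
\]
By Lemma~\ref{lem:barrier} and induction, $u(t)\le a_{j+1}$ whenever $t\le t_{j+1}\wedge T$ and $t<T_*$. The
definition of a gauge gives
\[
\Theta(a_{j+1})-\Theta(a_j)\asymp1/\omega(a_j)\asymp\Lambda^{2/\kappa}(t_{j+1}-t_j).
\]
Since $\rho$ is continuous and positive, $a_j\to\infty$. Hence $t_j\to\infty$ by \eqref{eq:osgood}. Given
$t\le T$ with $t<T_*$, choose $j$ with $t_j\le t<t_{j+1}$. Using $\omega\ge1$ for the last step from $a_j$ to
$a_{j+1}$, we find
\[
\Theta(u(t,x))\le\Theta(a_{j+1})\le\Theta(a_0)+C(1+\Lambda^{2/\kappa}t).
\]
The function $-u$ solves an equation of the same form, controlled by the reflected gauge. This gives the
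matching lower bound, so \eqref{eq:apriori} holds for $t<T_*$. By \eqref{eq:osgood}, $\Theta$ is a
homeomorphism of $\R$. Thus $u$ is bounded on bounded time intervals, and
Proposition~\ref{prop:smoothing} gives $T_*=\infty$. The Lipschitz property is (L3).
\end{proof}

\section{Proof of Lemma~\ref{lem:local}}\label{sec:local}

Since $1<\gamma<2$, the fixed point problem \eqref{eq:fixed} implies that, at each point with $t>0$,
\begin{equation}\label{eq:jet}
U=u\one+u'\cdot X+\sum_{\tau\in\cF_-,\ |\cI\tau|<\gamma}\Upsilon_\tau\,\cI\tau,\qquad
F(U)=\Upsilon_\one\one+\sum_{\tau\in\cF_-}\Upsilon_\tau\,\tau,
\end{equation}
where $u'\in\R^d$ and $\Upsilon_\one=\Gamma(u)(u',u')+g(u)\cdot u'+h(u)$. The term $h(U)$ has no components of
negative degree, so $h$ enters only through $\Upsilon_\one$.

We claim that for $\tau\in\cF_-$ the coefficient $\Upsilon_\tau$ is a function of $(u,u')$ alone, smooth in $u$
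and polynomial in $u'$ of degree at most $|\tau|+2-\kappa$. We argue by induction on the number of
integration symbols in $\tau$. Substituting the first expansion into $F$ expresses $\Upsilon_\tau$ as a
polynomial in $u'$, in derivatives of the coefficients at $u$, and in the $\Upsilon_{\tau'}$ for which
$\tau'$ is an argument of $\tau$. To bound the degree, give the monomial $(u')^k\tau$ the weight $|\tau|-|k|$.
In $U$, the terms without noise have weight $0$. The relevant terms with noise have weight at least $\kappa$,
by the induction hypothesis. The same lower bounds hold for any function of $U$, and in $DU$ they become $-1$
and $\kappa-1$. Hence every term of $F(U)$ that contains a noise has weight at least $\kappa-2$. This proves
the claim.

In particular, $\Upsilon_\tau$ is affine in $u'$, and it is independent of $u'$ if $|\tau|<-1$.

For a smooth model we have $\cR f(z)=(\Pi_zf(z))(z)$ \cite[Remark~3.15]{H0}, and $(\Pi_z\tau)(z)=0$ if $|\tau|>0$.
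Moreover, $\cR D_iU=\partial_iu$ and $(\partial_t-\Delta)u=\cR F(U)$ for $t>0$. Therefore
\begin{align}
\partial_iu(z)&=u_i'(z)+\sum_{|\tau|<-1}\Upsilon_\tau(u)\,(\Pi_z\cI_i\tau)(z),\label{eq:grad}\\
(\partial_t-\Delta)u(z)&=\Gamma(u)(u',u')+g(u)\cdot u'+h(u)
+\sum_{\tau\in\cF_-}\Upsilon_\tau(u,u')\,(\Pi_z\tau)(z).\label{eq:pde}
\end{align}
Solving \eqref{eq:grad} for $u'$ and substituting into \eqref{eq:pde} defines $F_Z$. Since
$U\in\mathcal D^{\gamma,\theta}$, we have $|u'|\lesssim t^{(\theta-1)/2}$, and \eqref{eq:grad} gives the same bound
for $\nabla u$. The right-hand side of \eqref{eq:pde} is thus locally bounded for $t>0$. By interior parabolic
regularity, $\nabla u$ is locally H\"older continuous. The right-hand side is then locally H\"older continuous
as well, so $u$ is a classical solution.\qed

\section{Finite-Time Explosion}\label{sec:explosion}

Both examples are built in the same way. We construct smooth models $Z^J$ that converge to a model $Z$, while
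the corresponding solutions $u^J$ from a fixed initial condition are not uniformly bounded on a fixed interval
$[0,t_\infty]$. By (L3), the solution for $Z$ then has $T_*\le t_\infty$. Throughout,
$\vartheta\colon[0,1]\to[0,1]$ is a smooth non-decreasing function that equals $0$ near $0$ and $1$ near $1$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By reflection we may assume that $\Theta(+\infty)<\infty$. We use only one component of $\sigma$ and the entry
$\Gamma^{11}$, and denote them by $\sigma$ and $\Gamma$. All other coefficients are zero. Let
$n=\lfloor2/\kappa\rfloor\ge2$ and $\mu=n\kappa/2\in(\frac12,1)$.

\smallskip\noindent\emph{Step 1: a family of models.}
Define $\beta_1=\Xi$ and $\beta_{k+1}=\cI_1\beta_k\,\cI_1\Xi$, and set
\[
\tau_1=\beta_n,\qquad\tau_2=\Xi\,\cI\beta_{n-1}.
\]
These two symbols have degree $n\kappa-2<0$. From \eqref{eq:jet}, their coefficients in $F(U)$ are
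\[
\Upsilon_1=c_1\Gamma^{n-1}\sigma^n,\qquad\Upsilon_2=c_2\Gamma^{n-2}\sigma^{n-1}\sigma',
\]
with constants $c_1,c_2>0$.

The choice of $\bar\gamma$ gives $\gamma<n\kappa$, and we also have $n\kappa>1$. Together with \eqref{eq:degree},
this has two consequences. First, a symbol in $\cF_-$ has at most $n$ noises, and if it has $n$ it contains no
$X$. Second, the only symbols of our structure that have $\tau_i$ as an argument are $\cI\tau_i$ and
$\cI_j\tau_i$.

Given distributions $\eta_1,\eta_2$ of parabolic regularity $n\kappa-2$, define a model on the remaining symbols as
follows. Let $G_{zz'}$ act by the substitution $X\mapsto X+z-z'$. Let $\Pi_z\tau_i=\eta_i$, and let $\Pi_z$ vanish on all
other non-polynomial symbols. The substitution fixes $\tau_i$ and does not produce it from any other symbol. Hence
$\Pi_zG_{zz'}=\Pi_{z'}$, and the analytic bounds and admissibility are immediate. The extension theorem
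\cite[Theorem~5.14]{H0} defines the model on $\cI\tau_i$ and its derivatives.

We obtain an admissible model $Z(\eta)$ that depends continuously on $\eta$ and is smooth if $\eta$ is. In the
smooth case, \eqref{eq:grad} and \eqref{eq:pde} reduce to
\begin{equation}\label{eq:pure}
(\partial_t-\Delta)u=\Gamma(u)(\partial_1u)^2+\Upsilon_1(u)\eta_1+\Upsilon_2(u)\eta_2.
\end{equation}

\smallskip\noindent\emph{Step 2: the coefficients.}
Let $a_0=0$ and $a_{j+1}=a_j+\rho_j$, where $\rho_j=\rho(a_j)$ and $\omega_j=\omega(a_j)$. Then $a_j\to\infty$,
$\rho_{j+1}\asymp\rho_j$, $\omega_{j+1}\asymp\omega_j$ and $\sum_j1/\omega_j<\infty$. On $I_j=[a_j,a_{j+1}]$ we use the
coordinate $s=(r-a_j)/\rho_j$. By a partition of unity, choose $\Gamma$ and $\sigma$ controlled by the gauge such that
$\Gamma\asymp1/\rho_j$ and $\sigma\asymp\rho_j\omega_j^{\kappa/2}$ on $I_j$, and
\[
\Gamma=1/\rho_j,\qquad\sigma=\rho_j\omega_j^{\kappa/2}e^{s^2/2}\qquad\text{for }\tfrac13\le s\le\tfrac23.
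\]
Then $\Upsilon_1\asymp\rho_j\omega_j^\mu$ on $I_j$. The ratio $q=\Upsilon_2/\Upsilon_1$ is bounded on $[0,\infty)$, and
on the middle third of $I_j$ it equals $c_3s$, with $c_3=c_2/c_1$.

Fix $\chi\in C_c^\infty((\frac13,\frac23))$ with $\int\chi=1$. On $I_j$ define
\[
Y_2(r)=-b_j\chi(s),\qquad Y_1(r)=\int_{a_j}^r\Bigl(\frac1{\Upsilon_1}-qY_2'\Bigr),\qquad
b_j=\frac1{c_3}\int_{I_j}\frac1{\Upsilon_1}\asymp\omega_j^{-\mu}.
\]
An integration by parts shows that $Y_1(a_{j+1})=0$. Thus both $Y_i$ vanish at the endpoints of $I_j$, and
\begin{equation}\label{eq:Y}
\Upsilon_1Y_1'+\Upsilon_2Y_2'=1,\qquad|Y_i'|\lesssim\omega_j^{-\mu}/\rho_j\quad\text{on }I_j.
\end{equation}

\smallskip\noindent\emph{Step 3: the exploding solution.}
Choose $T_j>0$ with $t_\infty=\sum_jT_j<\infty$ and $\omega_jT_j\to\infty$. Put $t_j=\sum_{l<j}T_l$ and
\[
u(t)=a_j+\rho_j\vartheta\bigl((t-t_j)/T_j\bigr),\qquad y_i^j(t)=Y_i(u(t))\qquad(t_j\le t\le t_{j+1}),
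\]
with $y_i^j=0$ at all other times. The $y_i^j$ are smooth and supported in disjoint intervals. By \eqref{eq:Y},
$[y_i^j]_\mu\lesssim(\omega_jT_j)^{-\mu}\to0$, so $\sum_jy_i^j$ converges in $C^\mu(\R)$. Therefore
$\eta_i^J=\partial_t\sum_{j\le J}y_i^j$ converges in the parabolic H\"older space of exponent $2\mu-2=n\kappa-2$, and
$Z^J=Z(\eta^J)$ converges to some $Z\in\cM$.

By \eqref{eq:Y}, the spatially constant function $u$ solves \eqref{eq:pure} with $\eta=\eta^J$ on $[0,t_{J+1}]$. The
maximum principle used for Proposition~\ref{prop:comparison} shows that it coincides with $u^J$ there. Hence
$u^J(t_{J+1})=a_{J+1}\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
The unknown has components $u_{pq}$ with $p,q\in\{0,1\}$. The noises $\xi_{pqs}$, with $s\in\{0,1\}$, are
complex-valued, so there are sixteen real noises. The system is
\begin{equation}\label{eq:system}
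(\partial_t-\partial_x^2)u_{pq}=\sum_{s=0}^1\operatorname{Re}\bigl(e^{iu_{1-p,s}}\,\xi_{pqs}\bigr).
\end{equation}
The two pairs $p=0$ and $p=1$ will take turns. While one pair rests with a gradient of size $k$, a noise of
frequency $k$ resonates with it and drives the other pair at a speed of almost $k^{2-\kappa}$.

The local theory (L1)--(L3) also holds for systems. Each pair is driven by functions of the other pair only, and
$\kappa>2/3$. Hence the symbols of negative degree generated by \eqref{eq:system} are $\Xi$, $X\Xi$ and
$\Xi\,\cI\Xi'$, where $\Xi$ and $\Xi'$ stand for real noises with \emph{different} first indices $p$.

\smallskip\noindent\emph{Step 1: an explicit solution.}
Fix $\kappa'\in(\kappa,1)$ and let $k_j=100^j$. For $j\ge1$ let $T_j=ck_j^{\kappa'-1}$, with $c$ chosen so that
$\sum_jT_j=t_\infty=\log2$, and put $t_j=\sum_{1\le l<j}T_l$. Define smooth functions $R_0,R_1$ on $[0,t_\infty)$ as
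follows. On $[t_j,t_{j+1}]$, with $p\equiv j$ modulo $2$, let
\[
R_p=k_j,\qquad R_{1-p}=k_{j-1}+(k_{j+1}-k_{j-1})\,\vartheta\bigl((t-t_j)/T_j\bigr).
\]
Let $f_0=\cos$ and $f_1=\sin$. Choose a smooth partition of unity $\chi_0+\chi_1=1$ on $\T$ with $|f_s'|\ge\frac12$ on
the support of $\chi_s$. Then
\[
u_{pq}=e^{-t}R_p(t)f_q(x),\qquad
\xi_{pqs}=e^{-t}\dot R_p(t)f_q(x)\chi_s(x)\,e^{-iu_{1-p,s}(t,x)}
\]
solve \eqref{eq:system} on $[0,t_\infty)$.

Let $\xi^j$ be the restriction of $\xi$ to $[t_j,t_{j+1}]$, extended by zero. It is smooth, and $\xi^j_{pqs}=0$ unless
$j\equiv1-p$. Let $Z^J$ be the canonical lift of $\sum_{j\le J}\xi^j$. The corresponding solution $u^J$ from $u(0)$ is the
classical one, so it equals $u$ on $[0,t_{J+1}]$. Thus $\|u^J(t_{J+1})\|_\infty\ge k_{J+1}/2$. It remains to prove that
$Z^J$ converges.

\smallskip\noindent\emph{Step 2: frequency localisation.}
The phase of $\xi^j_{pqs}$ is $-e^{-t}k_jf_s(x)$. On the support of $\chi_s$, its $x$-derivative has modulus in
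$[k_j/4,k_j]$. Consider a frequency $k$ with $|k|\notin[k_j/8,2k_j]$. By repeated integration by parts, the $k$-th spatial
Fourier coefficient of $\xi^j$ and each of its time derivatives decay faster than any power of $k_j+|k|$.

Hence each real component of $\xi^j$ can be written as $\zeta_j+\varrho_j$, where $\sum_j\varrho_j$ converges in
$C^\infty$ and $\zeta_j$ has spatial frequencies in $k_j/8\le|k|\le2k_j$. Since $k_j/T_j\asymp k_j^{2-\kappa'}$,
\[
\|\zeta_j\|_\infty\lesssim k_j^{2-\kappa'},\qquad\|\partial_t\zeta_j\|_\infty\lesssim k_j^{4-\kappa'}.
\]

A bounded function $f$ with no spatial frequencies in $(-k,k)$ has an $l$-th antiderivative in $x$ of size
$\lesssim k^{-l}\|f\|_\infty$, by the reverse Bernstein inequality. Let $\varphi_z^\lambda$ be a test function at scale
$\lambda\le1$, as in the definition of a model. Then
\begin{equation}\label{eq:bernstein}
|f(\varphi_z^\lambda)|\lesssim\bigl(1\wedge(k\lambda)^{-2}\bigr)\|f\|_\infty,\qquad
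\|K*f\|_\infty\lesssim k^{-2}\|f\|_\infty.
\end{equation}
The first bound uses $l=2$, and thus only two spatial derivatives of $\varphi$. The second follows by using $l=0$ and $l=3$
on the dyadic pieces of $K$. Consequently $w_j=K*\zeta_j$ satisfies
\begin{equation}\label{eq:w}
\|\partial_x^lw_j\|_\infty\lesssim k_j^{l-\kappa'}\quad(l\le2),\qquad\|\partial_tw_j\|_\infty\lesssim k_j^{2-\kappa'}.
\end{equation}

\smallskip\noindent\emph{Step 3: convergence of the models.}
We will use the elementary bounds
\begin{equation}\label{eq:sums}
\sum_jk_j^{2-\kappa}\bigl(1\wedge(k_j\lambda)^{-2}\bigr)\lesssim\lambda^{\kappa-2},\qquad
\sum_lk_l^{-\kappa}(1\wedge k_l\lambda)\lesssim\lambda^\kappa.
\end{equation}
The first of these, \eqref{eq:bernstein} and the spare factor $k_j^{\kappa-\kappa'}$ show that $\sum_j\xi^j$ converges in the
H\"older space of exponent $\kappa-2$. This settles the symbols $\Xi$ and $X\Xi$.

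For $\Xi\,\cI\Xi'$, the canonical lift is $\xi\,(K*\xi'-K*\xi'(z))$. Terms in which either factor comes from the $\varrho_j$
are classical products. They converge with a bound $\lambda^{\kappa-1}\le\lambda^{2\kappa-2}$. The other terms have the form
$\zeta_j(w_l'-w_l'(z))$ with $w_l'=K*\zeta_l'$. Because $\Xi$ and $\Xi'$ have different first indices, $j$ and $l$ have
different parity. In particular $j\ne l$. We claim that
\begin{equation}\label{eq:product}
\bigl|\bigl(\zeta_j\,(w_l'-w_l'(z))\bigr)(\varphi_z^\lambda)\bigr|
\lesssim k_j^{2-\kappa'}\bigl(1\wedge(k_j\lambda)^{-2}\bigr)\;k_l^{-\kappa'}(1\wedge k_l\lambda).
\end{equation}

If $k_l\lambda\le1$, then \eqref{eq:w} shows that $(w_l'-w_l'(z))\varphi_z^\lambda$ and its first two spatial derivatives obey
the bounds for $k_l^{1-\kappa'}\lambda$ times a test function at scale $\lambda$. We then apply \eqref{eq:bernstein} to
$\zeta_j$. If $k_l\lambda>1$, we treat $\zeta_jw_l'$ and $\zeta_jw_l'(z)$ separately. Since $j\ne l$, neither has a frequency in
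$(-k_j/10,k_j/10)$. Both are bounded by a multiple of $k_j^{2-\kappa'}k_l^{-\kappa'}$, so \eqref{eq:bernstein} applies again.
This proves \eqref{eq:product}.

By \eqref{eq:sums}, the sum of \eqref{eq:product} over $j\vee l>J$ is at most a multiple of
$k_J^{\kappa-\kappa'}\lambda^{2\kappa-2}$. Hence $Z^J$ is Cauchy on the symbols of negative degree. The bounds on the
integrated symbols and on the re-expansion maps follow from \cite[Theorem~5.14]{H0}. Thus $Z^J$ converges, which completes
the proof.
\end{proof}

\begin{thebibliography}{BCCH21}

\bibitem[AC09]{AC} B.~Andrews and J.~Clutterbuck. Time-interior gradient estimates for quasilinear parabolic
equations. \emph{Indiana Univ. Math. J.} 58 (2009), 351--380.

\bibitem[BB21]{BB} I.~Bailleul and Y.~Bruned. Locality for singular stochastic PDEs. arXiv:2109.00399.

\bibitem[BCCH21]{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev and M.~Hairer. Renormalising SPDEs in regularity
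structures. \emph{J. Eur. Math. Soc.} 23 (2021), 869--947.

\bibitem[BGHZ22]{BGHZ} Y.~Bruned, F.~Gabriel, M.~Hairer and L.~Zambotti. Geometric stochastic heat equations.
\emph{J. Amer. Math. Soc.} 35 (2022), 1--80.

\bibitem[BGN24]{BGN} Y.~Bruned, M.~Gerencs\'er and U.~Nadeem. Quasi-generalised KPZ equation. arXiv:2401.13620.

\bibitem[BHZ19]{BHZ} Y.~Bruned, M.~Hairer and L.~Zambotti. Algebraic renormalisation of regularity structures.
\emph{Invent. Math.} 215 (2019), 1039--1156.

\bibitem[CFG15]{CFG} G.~Cannizzaro, P.~K.~Friz and P.~Gassiat. Malliavin calculus for regularity structures: the
case of gPAM. arXiv:1511.08888.

\bibitem[CFW24]{CFW} A.~Chandra, G.~de Lima Feltes and H.~Weber. A priori bounds for 2-d generalised Parabolic
Anderson Model. arXiv:2402.05544.

\bibitem[CG25]{CG} I.~Chevyrev and M.~Gubinelli. Large field problem in coercive singular PDEs. arXiv:2510.20716.

\bibitem[CH16]{CH} A.~Chandra and M.~Hairer. An analytic BPHZ theorem for regularity structures. arXiv:1612.08138.

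\bibitem[Dav07]{Dav} A.~M.~Davie. Differential equations driven by rough paths: an approach via discrete
approximation. arXiv:0710.0772.

\bibitem[DKZ19]{DKZ} R.~C.~Dalang, D.~Khoshnevisan and T.~Zhang. Global solutions to stochastic reaction-diffusion
equations with super-linear drift and multiplicative noise. \emph{Ann. Probab.} 47 (2019), 519--559.

\bibitem[ES26]{ES26} S.~Esquivel and F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model
in the full subcritical regime. arXiv:2608.22911.

\bibitem[GH26]{GH} M.~Gerencs\'er and Y.-S.~Hsu. Variance renormalisation in regularity structures -- the case of
$2d$ gPAM. arXiv:2602.17369.

\bibitem[Hai14]{H0} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} 198 (2014), 269--504.

\bibitem[HS24]{HS} M.~Hairer and R.~Steele. The BPHZ theorem for regularity structures via the spectral gap
inequality. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

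\bibitem[IL90]{IL} H.~Ishii and P.-L.~Lions. Viscosity solutions of fully nonlinear second-order elliptic partial
differential equations. \emph{J. Differential Equations} 83 (1990), 26--78.

\bibitem[SS26]{SS26} J.~Sauer and R.~Steele. Pathwise global-in-time existence for the generalised KPZ equation in
the full subcritical regime. arXiv:2609.09096.

\bibitem[SZZ26]{SZZ} H.~Shen, R.~Zhu and X.~Zhu. Global well-posedness for generalized parabolic Anderson model on
the whole plane. arXiv:2606.26681.

\bibitem[Yin26]{Yin} K.~Ying. Non-explosion principles for branched rough differential equations with unbounded
coefficients. arXiv:2606.09904.

\end{thebibliography}

\end{document}
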